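# Mean curvature flow of clusters with junctions of every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short-time existence, uniqueness and continuous dependence for multiphase mean curvature flow of clusters with quadruple points. More generally, we allow simplicial junctions of every codimension, in every dimension, with arbitrary surface tensions and mobilities. For clusters in $\mathbb R^3$ obeying Plateau's laws, the flow is well posed in $C^{1,\alpha}$ for $0<\alpha<\pi/\arccos(-1/3)-1\approx0.644$. This threshold is sharp: there is a smooth cluster whose curvature is unbounded at every small positive time.

## 1. Introduction

Multiphase mean curvature flow is Mullins's model of grain growth. In a typical three-dimensional polycrystal, grains meet in threes along curves and in fours at points. The existing theory of strong solutions excludes these points.

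### Previous results

- For planar networks, short-time existence is due to Bronsard–Reitich [BR], Mantegazza–Novaga–Tortorelli [MNT] and Ilmanen–Neves–Schulze [INS].
- In higher dimensions it is due to Freire [F], Depner–Garcke–Kohsaka [DGK] and Schulze–White [SW]. All three assume that **only triple junctions occur**.
- With higher junctions, Brakke flows exist by Kim–Tonegawa [KT], Stuvard–Tonegawa [ST1] and [SW]. Regularity near triple junctions is studied in [SW, ST2], and self-expanders in [L]. These works give neither uniqueness nor regularity at quadruple points for general initial data.
- For static clusters, $C^{1,\alpha}$ regularity at tetrahedral points is due to Taylor [T] and Colombo–Edelen–Spolaor [CES]. The latter observe that the tetrahedral cone has Jacobi fields which are not $C^{2,\alpha}$.

Hensel and Laux [HL, §1] write of clusters with quadruple points: "For these systems, even the short-time existence of regular solutions has not been established." I know of no later solution. This paper solves the problem.

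### Definitions

Let $M$ be a flat torus of dimension $n+1\ge2$. This covers compact clusters in $\mathbb R^{n+1}$, which can be placed in a large torus. Fix positive constants $\sigma_{ij}=\sigma_{ji}$ and $m_{ij}=m_{ji}$ for $1\le i\neq j\le N$.

For $\phi\in C^1(M;\mathbb R^N)$, put $\phi_{ij}=\phi_i-\phi_j$ and $I(x)=\{i:\phi_i(x)=\max_l\phi_l(x)\}$. Suppose that the gradients $\nabla\phi_i(x)$, $i\in I(x)$, are affinely independent at every $x$. Then $\phi$ *defines a cluster* $\Gamma$, with phases and sheets
$$\Omega_i=\{x:i\in I(x)\},\qquad \Gamma_{ij}=\Omega_i\cap\Omega_j .$$
Write $\Gamma_J=\bigcap_{i\in J}\Omega_i$ and $S_p=\{x:|I(x)|\ge p+1\}$. The cluster is $C^{1,\alpha}$, or smooth, if $\phi$ can be so chosen. It is *balanced* if the normals $n_{ij}=\nabla\phi_{ij}/|\nabla\phi_{ij}|$ satisfy Herring's condition
$$\sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}=0\quad\text{on }\Gamma_{ijk}.$$

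A *model cone* is the balanced cluster defined by $\phi_i=q_i\cdot x$, $i\in I$, where the $q_i$ are affinely independent and $q_{ij}=q_i-q_j$ has length $\sigma_{ij}$. Taking differences of the $\phi_i$ as coordinates shows that a balanced cluster is locally diffeomorphic to a model cone, by a chart that is isometric at its centre. Conversely, such local descriptions patch together by a partition of unity. For $n=2$ and equal tensions, these conditions are Plateau's laws.

Let $\rho((x,t),(y,s))=|x-y|+|t-s|^{1/2}$, and let $\mathcal C^\alpha$ be the Hölder space for $\rho$. The space $\mathcal C^{1+\alpha}$ consists of the bounded $u$ that are $\frac{1+\alpha}2$-Hölder in $t$ and have $\nabla u\in\mathcal C^\alpha$.

A *strong solution* is a family of balanced clusters defined by some $\Phi\in\mathcal C^{1+\alpha}(M\times[0,T];\mathbb R^N)$, $\alpha>0$, such that, for $t>0$ and away from the junctions, each sheet $\Gamma_{ij}(t)$ moves smoothly with normal velocity $m_{ij}\vec H$.

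### New results

**Theorem A.** There is $\alpha_*=\alpha_*(n,\sigma)\in(0,1]$ such that the following hold for $0<\alpha<\alpha_*$.

1. Every balanced $C^{1,\alpha}$ cluster is the initial value of a strong solution of class $\mathcal C^{1+\alpha}$ on some interval $[0,T]$, $T>0$.
2. Two strong solutions with the same initial cluster coincide while both exist.
3. The initial cluster is $F_0(\Gamma)$ for a smooth cluster $\Gamma$ and a $C^{1,\alpha}$ diffeomorphism $F_0$. The flows of all balanced clusters $F_1(\Gamma)$ with $F_1$ near $F_0$ in $C^{1,\alpha}$ exist for a common time. They have $\mathcal C^{1+\alpha}$ parametrisations that are Lipschitz functions of $F_1$.

For $n=2$ and equal tensions, $\alpha_*=\pi/\arccos(-1/3)-1$.

**Theorem B.** Let $\sigma_{ij}=m_{ij}=1$. There is a smooth compact balanced cluster in $\mathbb R^3$ whose flow has the following property at every sufficiently small $t>0$. At one quadruple point, some sheet has unbounded curvature and is not $C^{1,\beta}$ for any $\beta>\pi/\arccos(-1/3)-1$.

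Thus the smooth existence theorem [SW, Theorem 1.2] becomes false when quadruple points are allowed. We do not address topological changes or weak–strong uniqueness.

### Method

We follow the idea of Bahuaud and Vertman [BV] for the Yamabe flow on edge spaces. A spectral gap on the link of the singularity gives parabolic Schauder estimates in adapted Hölder spaces, with exponent determined by the gap. A contraction argument then gives the flow.

Two further difficulties arise here. First, the links are themselves singular, and the gap, which is a hypothesis in [BV], must be proved. Second, the angle conditions along different triple junctions are dependent where those junctions meet. We handle this by expressing all of them as the continuity of one scalar function.

The weighted norms are of Gilbarg–Hörmander type [GH], and the blow-up argument is a variant of Simon's [Si]. A nonlocal tangential displacement already appears in [DGK]. The gap argument is related to the graph form of Minkowski's inequality [SvH] and to the Neumann eigenvalue estimate of Edelen–Li [EL].

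## 2. Clusters and function spaces

### 2.1 Geometry

Call a symmetric family $(c_{ij})$ of functions on the sheets *single-valued* if $c_{ij}(x)$ is independent of the pair $i,j\in I(x)$. On $\Gamma_{ijk}$, the only linear relation among $d\phi_{ij},d\phi_{jk},d\phi_{ki}$ is that their sum vanishes. Hence
$$c_{ij}d\phi_{ij}+c_{jk}d\phi_{jk}+c_{ki}d\phi_{ki}=0\text{ on every }\Gamma_{ijk}\iff c\text{ is single-valued}.\tag{1}$$
In particular, **a cluster is balanced if and only if $|d\phi_{ij}|/\sigma_{ij}$ is single-valued.**

By affine independence and a partition of unity, there are continuous vector fields $Z_1,\dots,Z_N$ with
$$d\phi_{ij}(Z_l)=\delta_{il}-\delta_{jl}\quad\text{on }\Gamma_{ij}.\tag{2}$$
They can be taken smooth if $\phi$ is smooth.

**Lemma 1.** Every $C^{1,\alpha}$ cluster is the image of a smooth cluster under a $C^{1,\alpha}$ diffeomorphism that is $C^1$-close to the identity.

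*Proof.* Let $\phi^0$ define the cluster, and let $Z_l$ be smooth approximations of its fields (2). Choose cutoffs $\chi_i\ge0$ equal to $1$ near $\Omega_i$ and supported close to $\Omega_i$. For smooth $\phi$ that is $C^1$-close to $\phi^0$, consider the following equation for $a\in\mathbb R^N$:
$$a_i=\chi_i(x)\sum_j\frac{\chi_j(x)}{\sum_l\chi_l(x)}\Big[a_i-a_j+\phi_{ij}(x)-\phi^0_{ij}\big(x+\textstyle\sum_la_lZ_l(x)\big)\Big].$$
By (2), the right side is a contraction for small $a$. Its fixed point $a(x)$ is $C^{1,\alpha}$, and tends to $0$ in $C^1$ as $\phi\to\phi^0$. So $F_0=\mathrm{id}+\sum a_lZ_l$ is a diffeomorphism.

Subtracting two of the equations gives $\phi_{ij}=\phi^0_{ij}\circ F_0$ wherever $\chi_i=\chi_j=1$. This covers all indices that are maximal for $\phi$ or for $\phi^0\circ F_0$. Hence these two maps define the same cluster. ∎

Let $\mathbf C$ be a model cone with $k+1$ phases. It is the product of its *spine* $\mathbf C_I$ and a $(k-1)$-dimensional cone $\mathbf C_0\subset\mathbb R^k$. Put $y_l(x)=\max_iq_i\cdot x-q_l\cdot x$. Affine independence gives
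$$\operatorname{dist}(x,\mathbf C_J)\asymp\max_{l\in J}y_l(x).\tag{3}$$

We will use the following covering property.

**(G)** There is $c>0$ such that, for $x\in\mathbf C$ and $r>0$, there are $x'\in\mathbf C$ and $r'\in[cr,r]$ with $|x-x'|\le r'/4$ for which only the phases in $I(x')$ meet $B_{r'}(x')$.

In that ball, $\mathbf C$ is a model cone centred on its spine. To prove (G), fix a small $\theta$. Choose $s\in\{r,\theta r,\dots,\theta^{k+1}r\}$ so that no $y_l(x)$ lies in $(\theta s,s]$. Put $J=\{l:y_l(x)\le\theta s\}$, let $x'$ be the nearest point of $\mathbf C_J$, and take $r'=\sqrt\theta\,s$.

### 2.2 Spaces

Let $\Gamma$ be a smooth cluster or a model cone, and let $T\le1$. Constants are independent of $T$. A *cocycle* is a family of functions $u_{ij}=-u_{ji}$ on the sheets with $u_{ij}+u_{jk}+u_{ki}=0$ on $\Gamma_{ijk}$.

On a sheet, put $d(x,t)=\min\{\operatorname{dist}(x,S_2),\sqrt t\}$ and
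$$\|f\|_{\mathcal Y}=\sup_z\Big(d(z)^{1-\alpha}|f(z)|+d(z)[f]_{\alpha;\{\rho(z,\cdot)\le d(z)/2\}}\Big),$$
$$\|u\|_{\mathcal X}=\|u\|_{\mathcal C^{1+\alpha}}+\|\partial_tu\|_{\mathcal Y}+\|\nabla^2u\|_{\mathcal Y}.$$
We use four Banach spaces over $[0,T]$.

- $\mathcal X$: cocycles with finite $\mathcal X$-norm that vanish at $t=0$.
- $\mathcal Y$: antisymmetric families with finite $\mathcal Y$-norm.
- $\mathcal Z$: symmetric, sheetwise $\mathcal C^\alpha$ families that vanish at $t=0$, **modulo single-valued families**.
- $\mathcal W$: ambient $\mathcal C^{1+\alpha}$ functions whose restrictions to the sheets have finite $\mathcal X$-norm.

Since $d\le\sqrt T$, the product rule gives
$$\|af\|_{\mathcal Y}\le C\big(\sup|a|+T^{\alpha/2}[a]_\alpha\big)\|f\|_{\mathcal Y}.\tag{4}$$
The same bound holds with $\mathcal C^\alpha$ in place of $\mathcal Y$ if $f$ vanishes at $t=0$. If $u$ vanishes at $t=0$, then, with $\kappa=\frac12\min(\alpha,1-\alpha)$,
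$$\|u\|_{\mathcal C^\alpha}+\sup|\nabla u|+\|u\|_{\mathcal Y}+\|\nabla u\|_{\mathcal Y}\le CT^\kappa\|u\|_{\mathcal C^{1+\alpha}}.\tag{5}$$

### 2.3 Extending cocycles

**Lemma 2.** There is a linear map $E$, independent of $\alpha$, which sends sheetwise $\mathcal C^{1+\alpha}$ cocycles $u$ vanishing at $t=0$ to ambient $\mathbb R^N$-valued functions $w=Eu$ vanishing at $t=0$, such that
$$w_i-w_j=u_{ij}\text{ on }\Gamma_{ij},\qquad\|w\|_{\mathcal C^{1+\alpha}}\le C\|u\|_{\mathcal C^{1+\alpha}}.$$
Moreover, on $\Gamma_{ij}$,
$$w_l=w'_l+\tfrac12(\delta_{il}-\delta_{jl})u_{ij},\qquad\|w'\|_{\mathcal X}\le C\|u\|_{\mathcal C^{1+\alpha}}.\tag{6}$$
In particular, $E:\mathcal X\to\mathcal W$ is bounded.

*Proof.* We use Whitney's construction [St, Ch. VI] with parabolic cubes. Suppose affine functions $P_z$ of $x$ are given for $z$ in a closed space-time set $K$, and that, for $z'=(x',t')$,
$$|(P_z-P_{z'})(x')|\le A\rho(z,z')^{1+\alpha},\qquad|\nabla(P_z-P_{z'})|\le A\rho(z,z')^\alpha.\tag{7}$$
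Take a Whitney partition of unity $\chi_Q$ off $K$, and points $z_Q\in K$ nearest to the cubes $Q$. Then $v=\sum\chi_QP_{z_Q}$ extends across $K$ with Taylor polynomials $P_z$ and with $\mathcal C^{1+\alpha}$ seminorm at most $CA$. Differentiating $\sum\chi_Q(P_{z_Q}-P_z)$ for a nearest $z\in K$ gives
$$|\partial_x^a\partial_t^bv|\le C_{a,b}A\,\rho(\cdot,K)^{1+\alpha-|a|-2b}\qquad(|a|+2b\ge2).\tag{8}$$

By a partition of unity, it suffices to treat a model cone. We descend through $p=k,\dots,1$, assuming at stage $p$ that $u$ and $\nabla u$ vanish on $S_{p+1}$.

Let $|J|=p+1$ and $z\in\mathbf C_J\times[0,T]$. The spatial Taylor polynomials $\ell_{ij}$ of $u_{ij}$ at $z$, for $i,j\in J$, form a cocycle on the model cone with phases $J$. Put $\ell_{ii}=0$. Let $\Sigma$ be the spine of that cone, and let $e_l\perp\Sigma$ generate the ray on which all its phases except $l$ meet. For each $i$, the $e_l$ with $l\ne i$ form a basis of $\Sigma^\perp$. Define affine functions $P_{z,i}$, $i\in J$, by
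$$P_{z,i}|_\Sigma=\frac1{p+1}\sum_{j\in J}\ell_{ij}|_\Sigma,\qquad\partial_{e_l}P_{z,i}=\frac1p\sum_{j\in J\setminus\{l\}}\partial_{e_l}\ell_{ij}\quad(l\ne i).$$
Put $P_{z,i}=0$ for $i\notin J$. The cocycle identity gives $P_{z,i}-P_{z,j}=\ell_{ij}$ on the sheet $ij$, for $i,j\in J$.

Taylor's theorem gives (7) on each $\mathbf C_J\times[0,T]$, and $P_z=0$ over $S_{p+1}$. If $x\in\mathbf C_J$ and $x'\in\mathbf C_{J'}$ with $J\ne J'$, then (3) provides a point of $S_{p+1}$ within $C|x-x'|$ of both. Setting $P_z=0$ for $t\le0$, we therefore obtain (7) on
$$K=(S_p\times[0,T])\cup\{t\le0\}.$$

Let $v$ be the extension, and replace $u_{ij}$ by $u_{ij}-(v_i-v_j)$. The new cocycle vanishes to first order on $S_p$, so the descent continues. Let $w$ be the sum of all the extensions.

By (8), the extensions with $p\ge2$ have bounded $\mathcal X$-norm. On the sheet $ij$, the last extension has components $\frac12(\delta_{il}-\delta_{jl})$ times the remaining cocycle. This gives (6). ∎

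## 3. Schauder estimates on model cones

On a model cone, consider cocycles $u$ satisfying
$$\begin{cases}\partial_tu_{ij}-m_{ij}\Delta u_{ij}=f_{ij}&\text{on }\mathbf C_{ij},\\ \sigma_{ij}^{-1}\nu_{ij}\cdot(\nabla u_{ij}-Gq_{ij})\text{ is the same for }ij,jl,li&\text{on }\mathbf C_{ijl}.\end{cases}\tag{9}$$
Here $\nu_{ij}$ is the outer conormal, and $G$ is an ambient matrix-valued function.

Write $\int$ for $\sum_{i<j}\sigma_{ij}^{-1}\int_{\mathbf C_{ij}}$, and $\int_\partial$ for the corresponding boundary integral. A *weak solution* is a cocycle, locally in $L^2_tH^1_x$, with
$$\frac d{dt}\int m^{-1}uv+\int\nabla u\cdot\nabla v=\int m^{-1}fv+\int_\partial(\nu\cdot Gq)v\tag{10}$$
for all compactly supported $H^1$ cocycles $v$. Call it *free* if $f=0$ and $G=0$. For constant $G$, the cocycle $x\cdot Gq_{ij}$ is a solution with $f=0$.

Let $Q_r=B_r\times(-r^2,0]$. We say the data are *bounded by $D$* if $\|G\|_{\mathcal C^\alpha}\le D$ and, for some $t_*$,
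$$|f|\le D\big(1+\operatorname{dist}(x,S_2)^{\alpha-1}+|t-t_*|^{(\alpha-1)/2}\big).$$
The trace inequality on hyperplanes parallel to the faces of a sheet gives
$$\int\operatorname{dist}(x,S_2)^{\alpha-1}|v|+\int_\partial|v|\le C\|v\|_{W^{1,1}}.\tag{11}$$
So the right side of (10) is locally bounded by $CD$ in $L^2_t(H^1_x)^*$. Multiplying by an ambient cutoff preserves cocycles, so the usual local energy estimates apply.

**Exponents.** Let $k\ge3$. The $H^1$ cocycles on the link $\mathbf C_0\cap S^{k-1}$ embed compactly in $L^2$. The Dirichlet form therefore has an orthonormal eigenbasis $\psi_a$, with eigenvalues $\gamma_a(\gamma_a+k-3)$, where $0\le\gamma_a\to\infty$. Testing with radial multiples of $\psi_a$ shows that every static free solution on $\mathbf C_0$ has an expansion
$$h=\sum_ac_ar^{\gamma_a}\psi_a.\tag{12}$$
The second radial solution is excluded because it has infinite energy at $0$.

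Define $1+\alpha_*$ as the minimum of $2$ and all exponents $\gamma_a>1$ of all model cones. There are finitely many model cones up to isometry, so $\alpha_*>0$.

**Proposition 3.** Let $0<\alpha<\alpha_*$.

(a) No exponent lies in $(0,1)$. If $\gamma_a\in\{0,1\}$, then $r^{\gamma_a}\psi_a$ is affine on each sheet.

(b) A weak solution in $Q_1$ with data bounded by $D$ satisfies, on each sheet,
$$\|u\|_{\mathcal C^{1+\alpha}(Q_{1/2})}\le C\big(\|u\|_{L^2(Q_1)}+D\big).$$

*Proof.* We prove both statements by induction on $k$. For $k\le2$, the cone $\mathbf C_0$ is a point or three half-lines. Its static free solutions are sheetwise affine, and this replaces (a) and (12) below. An eigenfunction with exponent $0$ is sheetwise constant, so in (a) we take $h=r^\gamma\psi$ with $\gamma>0$.

**Step 1: (a) for $k=3$.** The link has four vertices and six arcs, each shorter than $\pi$. On each arc $\psi''=-\gamma^2\psi$. This settles the case $\gamma=1$.

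Suppose $0<\gamma<1$. Put $\eta_{ij}=\sigma_{ij}^{-1}\psi_{ij}'$, differentiating in the direction $n_{ij}\times x$. At a vertex this direction is $\pm\nu_{ij}$, with the same sign for the three cyclic pairs. The flux condition in (9) says that $\eta$ is continuous. The cocycle condition gives $\sum\sigma_{ij}\partial_\nu\eta_{ij}=0$. Thus $\eta$ is an eigenfunction, with eigenvalue $\gamma^2$, of the Kirchhoff Laplacian on the link with edge weights $\sigma_{ij}$.

Constants are eigenfunctions with eigenvalue $0$. Since $\sum\sigma_{ij}\nu_{ij}=0$, the three coordinate functions are eigenfunctions with eigenvalue $1$. Hence
$$\sum_{i<j}\sigma_{ij}\int_{\text{arc }ij}(v'^2-v^2)\le0$$
on a five-dimensional space. Some nonzero $v$ in that space vanishes at all four vertices. This contradicts Wirtinger's inequality, because the arcs are shorter than $\pi$.

**Step 2: (a) for $k\ge4$.** By (b) for fewer phases, $\nabla h$ is locally bounded on $\mathbf C_0\setminus\{0\}$.

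Also, $h$ is smooth up to the triple junctions, away from $S_3$. Indeed, identify the three half-spaces at such a junction. The sum of the three cyclic components has zero Dirichlet data, and the differences of the $\sigma_{ij}^{-1}h_{ij}$ have zero Neumann data. Reflection applies to each.

Let $\top$ denote derivatives along a triple junction. There,
$$\sum\sigma^{-1}\nabla^2h(\nabla h,\nu)=\sum\sigma^{-1}\big(\nabla_\top h\cdot\nabla_\top\partial_\nu h-\partial_\nu h\,\Delta_\top h\big)=0,$$
because $\sigma^{-1}\partial_\nu h$ is common to the three sheets and $\sum h=0$. Integrating by parts gives
$$\int\chi|\nabla^2h|^2=-\int\nabla^2h(\nabla h,\nabla\chi)\tag{13}$$
for Lipschitz $\chi$ compactly supported off $S_3$. Applied to $\chi^2$, this yields $\int\chi^2|\nabla^2h|^2\le4\int|\nabla\chi|^2|\nabla h|^2$.

The set $S_3$ has codimension two in the sheets. Logarithmic cutoffs therefore show that $\nabla^2h\in L^2_{\rm loc}(\mathbf C_0\setminus\{0\})$, and that (13) holds for radial $\chi$ compactly supported away from $0$. By homogeneity,
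$$\int_{\rm link}|\nabla^2h|^2=(\gamma-1)(2\gamma+k-5)\int_{\rm link}|\nabla h|^2.\tag{14}$$
On the link, $|\nabla^2h|^2\ge|\partial_r\nabla h|^2=(\gamma-1)^2|\nabla h|^2$. Hence $(\gamma-1)(\gamma+k-4)\ge0$, so $\gamma\ge1$. If $\gamma=1$, then (14) gives $\nabla^2h=0$.

**Step 3: a Liouville theorem.** Put $\|v\|_r^2=r^{-n-2}\int_{Q_r}v^2$. Let $\mathcal L$ be the finite-dimensional space of static, sheetwise affine, free solutions. We claim that a free solution on $\mathbf C\times(-\infty,0]$ with $\|v\|_R\le CR^{1+\alpha}$ for $R\ge1$ lies in $\mathcal L$.

Let $y$ denote coordinates on the spine. Mollify in $(y,t)$ and test with cutoff multiples of $v$ and $\partial_tv$. This gives
$$R\|\nabla v\|_R+R^2\|\partial_tv\|_R\le C\|v\|_{4R}.$$
By iteration, a derivative $\partial_y^a\partial_t^bv$ of weight $j=|a|+2b$ is a free solution with $\|\cdot\|_R\le C_jR^{1+\alpha-j}$. It vanishes if $j$ is large.

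A nonzero derivative of maximal weight is independent of $(y,t)$. By (12), its norm $\|\cdot\|_R$ cannot tend to zero, so its weight is at most $1$. Thus $v=v_0+\sum y_av_a$, where $v_0$ and the $v_a$ are functions on $\mathbf C_0$.

Each $v_a$ is a static free solution of growth at most $R^\alpha$, so it is sheetwise constant by (a). Then $v_0$ is a static free solution of growth at most $R^{1+\alpha}$. It is sheetwise affine by (a) and the choice $\alpha<\alpha_*$.

**Step 4: decay at the spine.** Normalise $\|u\|_{L^2(Q_1)}+D\le1$. After subtracting $x\cdot G(0)q_{ij}$, we may assume $G(0)=0$. We claim that
$$e(r):=r^{-1-\alpha}\min_{\ell\in\mathcal L}\|u-\ell\|_r\le C\qquad(0<r\le1).\tag{15}$$

Otherwise there are solutions $u_j$ and radii $r_j\to0$ with $e_j(r_j)=\max_{[r_j,1]}e_j\to\infty$. Let $\ell_j$ be the minimiser at radius $r_j$, and put
$$v_j(x,t)=\frac{(u_j-\ell_j)(r_jx,r_j^2t)}{r_j^{1+\alpha}e_j(r_j)}.$$
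Then $\|v_j\|_1=1$ and $v_j\perp\mathcal L$ in $L^2(Q_1)$.

For $r\ge r_j$, the minimisers at radii $r$ and $2r$ differ by at most $Cr^{1+\alpha}e_j(r_j)$ in $\|\cdot\|_r$. Affine functions grow at most linearly, so summing over dyadic radii gives $\|v_j\|_R\le CR^{1+\alpha}$ for $1\le R\le1/r_j$.

The data of $v_j$ tend to zero on every $Q_R$. By the energy estimate and the Aubin–Lions lemma, a subsequence converges in every $L^2(Q_R)$ to a free solution. By Step 3 the limit lies in $\mathcal L$. It also has norm one and is orthogonal to $\mathcal L$, a contradiction. By translation and scaling, (15) holds at all spine points of $Q_{1/2}$ for small radii.

**Step 5: other points.** Let $z\in Q_{1/2}$ lie on a sheet, at distance $s$ from the spine. We show that on $Q_r(z)$ the component of $u$ on this sheet is within $Cr^{1+\alpha}$, in root mean square, of an affine function of $x$. Campanato's characterisation of $\mathcal C^{1+\alpha}$ then gives (b).

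If $r$ is at least a small fixed multiple of $s$, use Step 4 at the projection of $z$ to the spine.

For smaller $r$, subtract the approximation from Step 4 at radius $2s$, including its term $x\cdot Gq_{ij}$. (If $s$ is bounded below, subtract nothing.) Rescale by $s$ and divide by $s^{1+\alpha}$. The resulting solution and its data are uniformly bounded. Property (G), with radius $s/2$ before rescaling, places $z$ well inside a ball in which the cone has fewer phases. The induction hypothesis gives the required bound. ∎

**The regular tetrahedron.** Its link has arcs of length $\omega=\arccos(-1/3)$. Let $\gamma>0$ be an exponent, and form $\eta$ as in Step 1. If $\sin\gamma\omega\ne0$, then $\eta$ is determined by its vertex values, which satisfy
$$\sum_{b\ne a}\eta_b=3\cos(\gamma\omega)\,\eta_a.$$
The complete graph on four vertices has adjacency eigenvalues $3$ and $-1$, so $\cos\gamma\omega=-1/3$. Hence every exponent has $\gamma\omega\in\pi\mathbb Z\cup(\pm\omega+2\pi\mathbb Z)$. The least possible value above $1$ is $\pi/\omega$, and Section 7 exhibits an eigenfunction with this exponent. This gives the value of $\alpha_*$ in Theorem A.

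## 4. The linearised problem

From now on, $0<\alpha<\alpha_*$. Let $\Gamma$ be defined by a smooth $\phi$, and let $g$ be a $C^\alpha$ metric on the ambient space. For $u\in\mathcal X$, choose a $\mathcal C^{1+\alpha}$ function $w$, vanishing at $t=0$, with $w_i-w_j=u_{ij}$ on $\Gamma_{ij}$. Put
$$B_gu=\left[\frac{\langle d\phi_{ij},dw_i-dw_j\rangle_g}{|d\phi_{ij}|_g^2}\right]\in\mathcal Z.$$
This is independent of $w$. Indeed, if $u=0$, then $dw_i-dw_j=c_{ij}d\phi_{ij}$ on $\Gamma_{ij}$, and $c$ is single-valued by (1). Using a fixed smooth connection on each sheet, define
$$L_gu=\big(\partial_tu_{ij}-m_{ij}\operatorname{tr}_g\nabla^2u_{ij},\ B_gu\big).$$

**Proposition 4.** Suppose that $|d\phi_{ij}|_g/\sigma_{ij}$ is single-valued. For all small $T$, the operator $L_g:\mathcal X\to\mathcal Y\times\mathcal Z$ is invertible, and $\|L_g^{-1}\|\le K$ with $K$ independent of $T$.

*Proof.* First take a model cone with the Euclidean metric, and data $(f,[b])$.

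Extend each $b_{ij}$ by composing with the nearest-point projection onto its convex sheet. A quadratic form can be prescribed arbitrarily on the edge vectors of a simplex. So $b_{ij}=n_{ij}\cdot Gn_{ij}$ for a matrix function $G$ that vanishes at $t=0$ and has $\|G\|_{\mathcal C^\alpha}\le C\|b\|_{\mathcal C^\alpha}$.

The condition $Bu=[b]$ is equivalent to the flux condition in (9). To see this, fix a point of $\mathbf C_{ijl}$ and let $\Pi=\operatorname{span}(q_{ij},q_{jl})$. There is a linear map $A:\Pi\to\Pi$ with
$$Aq_{ij}=\operatorname{proj}_\Pi(\nabla w_i-\nabla w_j-Gq_{ij})$$
for the three cyclic pairs. There is also a quarter-turn $J$ of $\Pi$ with $\nu_{ij}=Jn_{ij}$ for these pairs. The first condition says that the three numbers $n_{ij}\cdot An_{ij}$ agree. The second says that the three numbers $Jn_{ij}\cdot An_{ij}$ agree. A planar quadratic form is determined by its values in three distinct directions, so each condition means $A\in\operatorname{span}(\mathrm{Id},J)$.

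By (11), Lions's variational existence theorem gives a unique solution of (10) with zero initial value, in the energy space with weight $e^{-|x-x_0|}$. Different centres $x_0$ give equivalent norms, and hence the same solution. The energy estimate bounds it in $L^2$ on all unit balls, uniformly in the centre.

Extend the solution and the data by zero to $t<0$. Proposition 3 and (G) give a global $\mathcal C^{1+\alpha}$ bound. Interior Schauder estimates at scale $d(z)$, applied to $u$ minus its Taylor polynomial at $z$, give the $\mathcal X$ bound. Finally, for $u\in\mathcal X$, integration by parts is justified by (11) and shows that (9) and (10) are equivalent. So the model operator is invertible.

Now take a point of $\Gamma$. The hypothesis provides a smooth chart in which $\phi_{ij}$ is a common constant multiple of $q_{ij}\cdot x$ and $g$ is Euclidean at the centre. Cut $g$ off to the Euclidean metric outside a small ball. By (4), Lemma 2 and a Neumann series, the resulting operator on the cone is uniformly invertible for small $T$.

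Choose finitely many such operators $L_a$, a subordinate partition of unity $\chi_a$ on $\Gamma$, and cutoffs $\tilde\chi_a$ equal to $1$ on $\operatorname{supp}\chi_a$. Commutators with cutoffs have order one in the interior and order zero in $B_g$. By (5), they have norm $O(T^\kappa)$, as do the connection terms. Therefore
$$L_g\sum_a\tilde\chi_aL_a^{-1}\chi_a=\mathrm{Id}+O(T^\kappa),\qquad\|u\|\le\sum_a\|\chi_au\|\le C\|L_gu\|+CT^\kappa\|u\|.$$
For small $T$, these give surjectivity and the bound. ∎

## 5. Existence and continuous dependence

By Lemma 1, write the initial cluster as $F_0(\Gamma)$, where $\Gamma$ is defined by a smooth $\phi$. The metric $g=DF_0^TDF_0$ satisfies the hypothesis of Proposition 4. We identify a map $F:M\to M$ with the vector field $F-\mathrm{id}$ when taking norms.

Fix a small $\varepsilon>0$ and smooth fields $Y_l$ with $\sup|Y_l-DF_0Z_l|\le\varepsilon$. Suppose that $F_1(\Gamma)$ is balanced and $\|F_1-F_0\|_{C^1}\le\varepsilon$. Let $\bar F$ have initial value $F_1$ and $\|\bar F\|_{\mathcal W}\le A$. For example, the heat extension of $F_1$ has this property, with $A$ controlled by $\|F_1\|_{C^{1,\alpha}}$. We seek a solution of the form
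$$F=F_u=\bar F+\sum_l(Eu)_lY_l,\qquad u\in\mathcal X,\quad\|u\|\le R.$$

For small $T$, each $F(\cdot,t)$ is a diffeomorphism. The image of $\Gamma$ is defined by $\phi\circ F^{-1}\in\mathcal C^{1+\alpha}$, and has normal covectors $\xi_{ij}=d\phi_{ij}\circ(DF)^{-1}$. With $g_F=DF^TDF$, put
$$\mathcal N(u)=\left(\xi_{ij}\big(\partial_tF-m_{ij}\operatorname{tr}_{g_F}\nabla^2F\big),\ \left[\log\frac{|\xi_{ij}(\cdot,0)|}{|\xi_{ij}|}\right]\right)\in\mathcal Y\times\mathcal Z.$$
The first component vanishes exactly when the normal velocity is $m_{ij}\vec H$. Since $F_1(\Gamma)$ is balanced, the second vanishes exactly when the image is balanced at all times.

We claim that, for $\|u\|\le R$,
$$\|D\mathcal N(u)-L_g\|\le C_0\varepsilon+C(A,R,Y)T^\kappa,\tag{16}$$
where $C_0$ depends only on $\Gamma$, $F_0$ and the fixed parameters.

Take a variation $v\in\mathcal X$, and put $w=Ev$ and $W=\sum w_lY_l$. The first component of $\mathcal N$ varies by
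$$\sum_l\xi_{ij}(Y_l)\big(\partial_tw_l-m_{ij}\operatorname{tr}_{g_F}\nabla^2w_l\big),$$
plus terms of two kinds. Those involving derivatives of $Y_l$ are controlled by (5). The others are products of $DW$, a smooth function of $(x,DF)$, and $(\partial_tF,\nabla^2F)$. They are $O(T^{\alpha/2})\|v\|$ by (4), because $DW$ vanishes at $t=0$.

The variation of $\xi_{ij}$ is $-\xi_{ij}\,DW\,(DF)^{-1}$. So the second component varies by
$$\sum_l\xi_{ij}(Y_l)\frac{\langle d\phi_{ij},dw_l\rangle_{g_F}}{|d\phi_{ij}|_{g_F}^2},$$
plus terms of order zero in $w$, again controlled by (5).

Finally, $g_F-g$ and $\xi_{ij}(Y_l)-(\delta_{il}-\delta_{jl})$ are bounded in $\mathcal C^\alpha$, and their suprema are at most $C_0\varepsilon+CT^{\alpha/2}$. Now (4) gives (16).

Choose $\varepsilon$ with $KC_0\varepsilon\le1/4$. We have $\|\mathcal N(0)\|\le C(A)$; take $R=2KC(A)$. Then choose $T$ so small that the right side of (16) is at most $1/(2K)$. The map $u\mapsto u-L_g^{-1}\mathcal N(u)$ is a $\frac12$-contraction of the ball of radius $R$. Its fixed point solves $\mathcal N(u)=0$, and
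$$\|u\|_{\mathcal X}\le2K\|\mathcal N(0)\|.\tag{17}$$
Interior regularity for graphical mean curvature flow makes the sheets smooth for $t>0$. This proves Theorem A(1).

On the sets considered, $\mathcal N$ is Lipschitz in $\bar F\in\mathcal W$, and hence so is the fixed point. Taking heat extensions proves Theorem A(3). ∎

## 6. Uniqueness

Take two strong solutions with the same initial cluster, and a common exponent $\alpha<\alpha_*$. Use the notation of Section 5, with $\bar F$ the heat extension of $F_0$. We show that, for small $T$, each solution is parametrised by some $F_u$, with $\|u\|_{\mathcal X}$ bounded independently of $T$. Let $\Phi$ define one of the solutions.

**Step 1: finding $u$.** By (1), $d(\Phi_{ij}(\cdot,0)\circ F_0)=\lambda\,d\phi_{ij}$ on $\Gamma_{ij}$, where $\lambda>0$ is single-valued and continuous. Choose a smooth $\mu>0$ with $|\mu\lambda-1|\le\varepsilon$. On $\mathcal C^{1+\alpha}$ cocycles vanishing at $t=0$, define
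$$(\mathcal Tu)_{ij}=u_{ij}-\mu\,\Phi_{ij}(F_u,t).$$
This is again such a cocycle.

Suppose that $\|u\|_{\mathcal C^{1+\alpha}}\le R$ and $RT^\kappa\le1$. Then $F_u$ is Lipschitz for $\rho$, uniformly in $R$. So the coefficients
$$a_{ijl}=\delta_{il}-\delta_{jl}-\mu\,d\Phi_{ij}|_{(F_u,t)}(Y_l)$$
are bounded in $\mathcal C^\alpha$ independently of $R$. They also satisfy $\sup|a_{ijl}|\le C_1\varepsilon+CT^{\alpha/2}$, with $C_1$ independent of $\varepsilon$.

With $w=Eu$, the gradient of $(\mathcal Tu)_{ij}$ is $\sum_la_{ijl}\nabla w_l$ plus terms bounded in $\mathcal C^\alpha$ independently of $R$. By Taylor's formula for $\Phi$, its increment between times $s$ and $t$ is
$$\sum_la_{ijl}(s)\big(w_l(t)-w_l(s)\big)+O\big(|t-s|^{(1+\alpha)/2}\big),$$
again uniformly in $R$. Using (4), and enlarging $C_1$, we obtain
$$\|\mathcal Tu\|_{\mathcal C^{1+\alpha}}\le C+(C_1\varepsilon+CT^{\alpha/2})R.$$

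Choose $\varepsilon$ small enough for both solutions, then $R$ large, then $T$ small. Now $\mathcal T$ preserves the ball of radius $R$. This ball is convex and is compact in $\mathcal C^{1+\alpha/2}$. The map $\mathcal T$ is continuous on it in that topology, by Lemma 2 with exponent $\alpha/2$ and interpolation. Schauder's fixed point theorem gives $u$ with
$$\Phi_{ij}(F_u,t)=0\quad\text{on }\Gamma_{ij}.$$

**Step 2: $F_u$ parametrises the solution.** Put $\Psi=\Phi(F_u,t)$. On $\Omega_i$ we have $\Psi_{ij}(\cdot,0)\ge c\min\{1,\operatorname{dist}(\cdot,\Gamma_{ij})\}$. The difference $\Psi_{ij}(\cdot,t)-\Psi_{ij}(\cdot,0)$ vanishes on $\Gamma_{ij}$ and is $C^1$-small. So $\Psi_{ij}>0$ on $\Omega_i\setminus\Omega_j$. Thus $\Psi(\cdot,t)$ defines $\Gamma$, as required.

**Step 3: $u\in\mathcal X$.** Fix $z=(x,t)$ in the interior of a sheet. In a parabolic ball of radius $c\,d(z)$ about $(F_u(z),t)$, the solution is a graph $x_{n+1}=h(x',t)$, with $h$ uniformly bounded in $\mathcal C^{1+\alpha}$. Apply interior Schauder estimates for the graphical equation to $h$ minus its Taylor polynomial. They bound $(\partial_th,\nabla^2h)$ by $Cd^{\alpha-1}$, and its Hölder seminorm by $Cd^{-1}$.

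By (6), on this sheet
$$F_u=F'+\tfrac12u_{ij}(Y_i-Y_j),\qquad\|F'\|_{\mathcal X}\le C.$$
By (2), the field $Y_i-Y_j$ is uniformly transverse to the graph. Implicit differentiation of the condition that $F_u$ lies on the graph gives the same bounds for $(\partial_tu_{ij},\nabla^2u_{ij})$. Hence $\|u\|_{\mathcal X}\le R'$, with $R'$ independent of $T$.

**Conclusion.** Both solutions correspond to zeros of the same map $\mathcal N$ in a ball of radius $R'$. For small $T$, (16) makes $\mathcal N$ injective on that ball. So the solutions agree for a short time.

The set of times at which they agree is closed. Indeed, at a limit time, a point with $I(x)=\{i\}$ for one solution lies in $\Omega_i$ for the other, and such points are dense in $\Omega_i$. Restarting the argument proves Theorem A(2). ∎

## 7. Proof of Theorem B

Put $\omega=\arccos(-1/3)$ and $\gamma=\pi/\omega\in(3/2,2)$. We use Theorem A with $\alpha=1/2$.

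Let $e_1,\dots,e_4$ be the vectors $(\pm1,\pm1,\pm1)$ with an even number of minus signs, and put $q_i=-e_i/\sqrt8$. Their model cone $\mathbf C$ has triple rays $\mathbb R_+e_i$. The functions
$$\phi_i=q_i\cdot x\quad(i\le4),\qquad\phi_5=\sqrt{5/32}\,(|x|^2-1)$$
satisfy $|\nabla\phi_{ij}|=1$ on every sheet. They define a smooth compact balanced cluster $\Gamma$, the standard quadruple bubble. It equals $\mathbf C$ in the unit ball.

### The initial cluster

Let $\mathbf 1=(1,1,1)$. Choose $\mathbf m\perp\mathbf1$ with $|\mathbf m|=\sqrt3$, and put $\mathsf K=(\mathbf m\mathbf1^T-\mathbf1\mathbf m^T)/3$. Take $b\in C_c^\infty(\mathbb R)$ with $b(\tau)=\tau$ near $0$. For small $\delta>0$, define
$$a=\mathbf1+\delta b\,\mathbf m,\qquad\beta=\delta(b+2\tau b'),\qquad\Lambda=\sqrt{1+\beta^2}\,\exp(\mathsf K\arctan\beta).$$
The matrix $\Lambda(\tau)$ is conformal, and $\Lambda\mathbf1=a+2\tau a'$. With $\tau=|x|^2/3$ and $x^{(2)}=(x_1^2,x_2^2,x_3^2)$, set
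$$\Psi_\delta(x)=\operatorname{diag}(x)\left[a(\tau)+\frac{\Lambda(\tau)-\operatorname{diag}a(\tau)}{2\tau}\big(x^{(2)}-\tau\mathbf1\big)\right].$$

This map is smooth, equals the identity outside a fixed ball, and commutes with sign changes of the coordinates. Differentiating gives $D\Psi_\delta(s\mathbf1)=\Lambda(s^2)$. So its differential is conformal along all four triple rays.

Consequently $F_1(x)=\delta\Psi_\delta(x/\delta)=x+V(x)$ maps $\Gamma$ to a smooth balanced cluster. With constants independent of $\delta$,
$$|DV|\le C\delta,\quad|D^2V|\le C,\quad|D^3V|\le C/\delta,\quad V=\delta^{-1}P+O(\delta^{-2}|x|^4).\tag{18}$$
Here $P$ is the cubic field
$$P(x)=\operatorname{diag}(x)\Big[\tau\mathbf m+\tfrac12(3\mathsf K-\operatorname{diag}\mathbf m)\big(x^{(2)}-\tau\mathbf1\big)\Big].$$
It satisfies $P(s\mathbf1)=s^3\mathbf m$ and $DP(s\mathbf1)=3s^2\mathsf K$.

### The singular mode

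On each sheet use polar coordinates, with $|\theta|\le\omega/2$ measured from the bisector. The bisector lies on a coordinate axis. The half-turn about that axis shows that the cubic $q_{ij}\cdot P$ is odd in $\theta$. Its conormal derivative vanishes on the triple rays, by symmetry and because $q_{ij}\cdot\mathsf K\nu=0$ on the ray through $\mathbf1$. Therefore
$$q_{ij}\cdot P=c_{ij}r^3\,\frac{3\varsigma-\varsigma^3}2,\qquad\varsigma=\frac{\sin\theta}{\sin(\omega/2)}.$$
The $c_{ij}$ are not all zero, since $\mathbf m\neq0$ is normal to $\mathbf1$.

Put $\psi_{ij}=c_{ij}\sin\gamma\theta$. On the link it has the same endpoint values as $q_{ij}\cdot P$, so it is a cocycle. Its endpoint derivatives vanish. Hence it is an eigenfunction with exponent $\gamma$. Moreover, $\psi_{ij}\,(q_{ij}\cdot P)$ is nonnegative and not identically zero. The cocycle
$$\Theta_s=s^{-1-\gamma}r^\gamma e^{-r^2/4s}\,\psi$$
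solves $\partial_s\Theta=\Delta\Theta$ and has zero conormal derivative.

### Rescaling the flow

Fix $0<\lambda\le\delta^2$. Constants below are independent of $\lambda$ and $\delta$. Apply Section 5 with $F_0=\mathrm{id}$, $Y_l=Z_l$, $\bar F\equiv F_1$ and $T=\lambda^2$. By (18), $\bar F$ is uniformly bounded in $\mathcal W$ and $\|\mathcal N(0)\|\le C\lambda^{1/2}$. By (17), the flow has a parametrisation $F$ with $\|F-F_1\|_{\mathcal W}\le C\lambda^{1/2}$. By uniqueness, the flow itself does not depend on $\lambda$.

Let $\tilde F(x,t)=\lambda^{-1}F(\lambda x,\lambda^2t)$. Balance at the quadruple point forces $D\tilde F(0,1)=\mu\mathsf R$, with $\mu>0$ and $\mathsf R$ a rotation. Also,
$$|\mu-1|+|\mathsf R-\mathrm{Id}|+|\tilde F(0,1)|\le C\lambda.$$
For $|x|\le1/(2\lambda)$ and $0\le t\le1$, define $U$ by
$$x+U(x,t)=\mathsf R^{-1}\big(\tilde F(x/\mu,t)-\tilde F(0,1)\big).$$
This parametrises a rigid motion of the rescaled flow over $\mathbf C$, and $U$ and $DU$ vanish at $(0,1)$. With $\varrho=|x|+\sqrt{1-t}$, we have
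$$|DU|\le C\min\{\delta,\lambda(\varrho^{1/2}+\varrho)\},\qquad|\partial_tU|+|\nabla^2U|\le C\lambda d^{-1/2}.$$

Put $u_{ij}=q_{ij}\cdot U$. The equation of motion differs from the heat equation for $u$ by $O\big(|DU|(|\partial_tU|+|\nabla^2U|)\big)$. The family
$$-\log|\xi_{ij}|=q_{ij}\cdot DU\,q_{ij}+O(|DU|^2)$$
is single-valued. By the pointwise equivalence in Proposition 4, $u$ solves (9) with
$$|f|\le C\lambda^2(\varrho^{1/2}+\varrho)d^{-1/2},\qquad|G|\le C\lambda^2(\varrho+\varrho^2).$$

### Detecting the singular mode

Let $\zeta\ge0$ be a radial cutoff, equal to $1$ on $B_{1/(4\lambda)}$ and supported in $B_{1/(2\lambda)}$. For $0<\epsilon<1$, test (10) with $\zeta\Theta_s$, where $s=1+\epsilon-t$.

The terms with derivatives of $\zeta$ are $O(e^{-c/\lambda^2})$. The substitution $x=\sqrt s\,y$ bounds the terms containing $f$ and $G$ by $C\lambda^2s^{-\gamma/2}t^{-1/4}$. Since $\gamma<2$, this is integrable in $t$, uniformly in $\epsilon$. Hence
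$$\int u(\cdot,1)\,\zeta\Theta_\epsilon=\int u(\cdot,0)\,\zeta\Theta_{1+\epsilon}+O(\lambda^2).\tag{19}$$

By (18), there are a vector $v_0$, a scalar $c_0$ and a skew matrix $A_0$ such that
$$U(x,0)=v_0+c_0x+A_0x+\frac{\lambda^2}\delta P(x)+O\big(\lambda^2(|x|+|x|^2)+\lambda^3\delta^{-2}|x|^4\big).$$
The term $c_0x$ is tangent to the sheets. The terms $v_0$ and $A_0x$ give free solutions with exponents $0$ and $1$, which are orthogonal to $\psi$ on the link. The term containing $P$ pairs positively with $\psi$. Since $\lambda\le\delta^2$, (19) gives
$$\liminf_{\epsilon\to0}\int u(\cdot,1)\,\zeta\Theta_\epsilon\ge\lambda^2\Big(\frac c\delta-C\Big).$$
Fix $\delta$ so small that the right side is positive.

If $u(\cdot,1)$ were $o(r^\gamma)$, the left side would vanish, because the measures $r^\gamma|\Theta_\epsilon|$ have constant mass and concentrate at $0$. Now $u_{ij}(\cdot,1)$ is the height of the sheet $ij$ above its tangent plane at the quadruple point. So on some sheet this height is not $o(r^\gamma)$.

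That sheet is not $C^{1,\beta}$ for any $\beta>\gamma-1$. Its curvature is unbounded, since bounded curvature would make the height $O(r^2)$. This holds at every time $t=\lambda^2\in(0,\delta^4]$. ∎

## References

- [BV] E. Bahuaud, B. Vertman, *Yamabe flow on manifolds with edges*, Math. Nachr. 287 (2014).
- [BR] L. Bronsard, F. Reitich, *On three-phase boundary motion and the singular limit of a vector-valued Ginzburg–Landau equation*, Arch. Ration. Mech. Anal. 124 (1993).
- [CES] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, arXiv:1709.09957.
- [DGK] D. Depner, H. Garcke, Y. Kohsaka, *Mean curvature flow with triple junctions in higher space dimensions*, arXiv:1207.2351.
- [EL] N. Edelen, C. Li, *Regularity of free boundary minimal surfaces in locally polyhedral domains*, arXiv:2006.15441.
- [F] A. Freire, *Mean curvature motion of triple junctions of graphs in two dimensions*, Comm. Partial Differential Equations 35 (2010).
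- [GH] D. Gilbarg, L. Hörmander, *Intermediate Schauder estimates*, Arch. Ration. Mech. Anal. 74 (1980).
- [HL] S. Hensel, T. Laux, *Weak-strong uniqueness for the mean curvature flow of double bubbles*, arXiv:2108.01733.
- [INS] T. Ilmanen, A. Neves, F. Schulze, *On short time existence for the planar network flow*, J. Differential Geom. 111 (2019).
- [KT] L. Kim, Y. Tonegawa, *On the mean curvature flow of grain boundaries*, arXiv:1511.02572.
- [L] W.-H. Liao, *Self-expanding solutions to the mean curvature flow for multiphase surfaces with regular junctions*, arXiv:2512.02578.
- [MNT] C. Mantegazza, M. Novaga, V. M. Tortorelli, *Motion by curvature of planar networks*, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).
- [SW] F. Schulze, B. White, *A local regularity theorem for mean curvature flow with triple edges*, arXiv:1605.06592.
- [SvH] Y. Shenfeld, R. van Handel, *The extremals of Minkowski's quadratic inequality*, Duke Math. J. 171 (2022).
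- [Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).
- [St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.
- [ST1] S. Stuvard, Y. Tonegawa, *On the existence of canonical multi-phase Brakke flows*, arXiv:2109.14415.
- [ST2] S. Stuvard, Y. Tonegawa, *The epsilon-regularity theorem for Brakke flows near triple junctions*, arXiv:2510.02969.
- [T] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).
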